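\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{informal}[theorem]{Informal Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator{\sm}{sm}
\DeclareMathOperator{\del}{del}
\DeclareMathOperator{\ex}{ex}
\newcommand{\T}{\mathcal T}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\epsilon}

\title{Decremental Min-Cost Flow in Deterministic\\ $m\cdot 2^{O(\sqrt{\log m\log\log m})}$ Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a deterministic algorithm that decides, after each of $Q$ edge deletions, capacity decreases and cost increases, whether a directed $m$-edge graph still has a flow of cost at most $F$. Its total time is $(m+Q)\,2^{O(\sqrt{\log m\log\log m})}$. The previous overheads, due to van den Brand et al.\ (FOCS 2024), were $2^{O(\log^{3/4}m\log\log m)}$ with randomization and $2^{O(\log^{5/6}m\log\log m)}$ without. The same improvement holds for static minimum-cost flow and maximum flow.

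The gain comes from a deterministic fully-dynamic tree cut sparsifier for capacitated graphs with quality $\log^{O(L)}m$ and amortized update time $m^{O(1/L)}\log^{O(L)}m$. It rests on two ideas. First, after setting aside a small fraction of the edges, an expander hierarchy can be maintained without contraction, so that its losses add instead of multiplying. Second, the larger losses of deterministic expander decomposition can be made to telescope across the layers of the data structure.
\end{abstract}

\section{Introduction}

A graph is \emph{decremental} if its updates can only make flow problems harder: edges are deleted, capacities fall and costs rise. We study the following problem on such graphs. It captures approximate min-cost flow value, maximum flow value and $s$-$t$ distance.

\begin{definition}
In \emph{decremental thresholded min-cost flow} we are given a decremental directed graph with $m$ edges, integer capacities in $[0,U]$, integer costs in $[-C,C]$, an integer demand vector and a threshold $F$. Initially and after every update we must say whether some feasible flow routes the demand at cost at most $F$.
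\end{definition}

Van den Brand, Chen, Kyng, Liu, Meierhans, Probst Gutenberg and Sachdeva \cite{source} gave the first almost-linear time algorithm for this problem. For polynomially bounded $C,U$ it handles $Q$ updates in randomized time $(m+Q)2^{O(\log^{3/4}m\log\log m)}$, or in deterministic time $(m+Q)2^{O(\log^{5/6}m\log\log m)}$. To our knowledge these are still the best bounds in terms of $m$, even for the static problem. We improve both with one deterministic algorithm.

\begin{theorem}\label{thm:main}
For $C,U\le 2^{\log^{O(1)}m}$, decremental thresholded min-cost flow with $Q$ updates can be solved deterministically in total time $(m+Q)\cdot2^{O(\sqrt{\log m\log\log m})}$.
\end{theorem}

We keep the outer framework of \cite{source}. An interior point method (IPM) on the dual problem repeatedly shifts vertex potentials along an approximate \emph{min-ratio cut} of a changing undirected graph. These cuts are read off a \emph{tree cut sparsifier}, a tree that preserves the minimum cut between any two vertex sets up to a factor called its \emph{quality}. The overhead of the method is polynomial in the quality and the update time of the tree. Our contribution is a better tree.

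\begin{informal}[see Theorem~\ref{thm:tree}]
For $1\le L\le\log m$, a tree cut sparsifier of quality $\log^{O(L)}m$ for a capacitated graph can be maintained deterministically under edge insertions and deletions in amortized time $m^{O(1/L)}\log^{O(L)}m$.
\end{informal}

We do not obtain $m\log^{O(1)}m$ time, which remains open even statically. Our bound is what results from balancing a polylogarithmic loss in each of $L$ layers against a size reduction of $m^{1/L}$ per layer.

\subsection{Comparison to Earlier Minimum-Cost Flow Algorithms}

The almost-linear time algorithms nest several recursions, and the nesting determines the exponent of $\log m$ in the overhead. Up to $\log\log m$ factors, this exponent is $7/8$ in \cite{CKL22} and $17/18$ in its derandomization \cite{det23}. It is $20/21$ in the recent incremental algorithm \cite{KMPS26}, which simplifies and speeds up \cite{CKL24}.

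In \cite{source}, each of $L$ batching layers contains an entire expander hierarchy, which loses a factor of about $2^{\sqrt{\log m}}$. Balancing $2^{L\sqrt{\log m}}$ against $m^{1/L}$ gives the exponent $3/4$. Derandomization puts a third recursion inside each expander decomposition and gives $5/6$. We arrange for the losses of the three recursions to accumulate only once.

\subsection{Applications}

\paragraph{Application \#1: Static min-cost flow.} The following is proved in Section~\ref{sec:extract}.
\begin{corollary}\label{cor:static}
For integer data bounded by $m^{O(1)}$, an exact minimum-cost flow, and hence a maximum flow, can be computed deterministically in time $m\cdot2^{O(\sqrt{\log m\log\log m})}$.
\end{corollary}

\paragraph{Application \#2: Approximate decremental flows and distances.} Suppose costs are positive. As in \cite{source}, we can run Theorem~\ref{thm:main} with the $O(\eps^{-1}\log(mCU))$ thresholds $(1+\eps)^i$. This maintains a $(1+\eps)$-approximation of the optimal cost, and in particular of a directed $s$-$t$ distance, in deterministic time $\eps^{-1}(m+Q)2^{O(\sqrt{\log m\log\log m})}$.

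\paragraph{Application \#3: Fully-dynamic cuts.} Take $L$ constant and capacities polynomially bounded. For every fixed $\eps>0$ we get a deterministic tree cut sparsifier with polylogarithmic quality and depth, and with amortized update time $O(m^\eps)$. It answers approximate $s$-$t$ min-cut queries in polylogarithmic time.

\subsection{Related Work}

\paragraph{Dynamic cut sparsifiers.} Dynamic tree cut sparsifiers were introduced for unit capacities in \cite{GRST21} and extended to general capacities in \cite{source}. Goranci et al.\ \cite{GHKMZ26} obtain a trade-off of the same shape as ours with a random collection of $j$-trees \cite{Mad10}. Their collection preserves each fixed cut with high probability. The IPM chooses its updates adaptively and asks about all cuts at once, and our tree supports this. Dynamic min-ratio cuts also underlie the decremental shortest-path algorithm of \cite{CLMW26}.

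\paragraph{Ideas we build on.} The dual IPM, the passing of a small core graph to the next layer, and the layer-by-layer detection of potential changes follow \cite{source}. Hierarchies in which the edges between subclusters are well linked go back to R\"acke \cite{Rac02}. See \cite{PT07} for hierarchies defined by edge levels, and \cite{LRW25} for a static bottom-up construction without contraction. Refining decremental expander decompositions appear in \cite{HKPW23,SP24}, and expander pruning in \cite{SW19}. Our static routine uses the cut-matching game of \cite{KKOV07}, played recursively on many groups at once as in \cite{CGL20,CS20}, with routing in the style of \cite{GK07}. We need variants of these tools and prove them here. The capped hierarchy of Section~\ref{sec:layer} and the accounting by masses are, to our knowledge, new.

\paragraph{Paper Organization.} Section~\ref{sec:overview} is an overview. Section~\ref{sec:tree} builds the tree cut sparsifier, Section~\ref{sec:ratio} turns it into a min-ratio cut data structure, and Section~\ref{sec:ipm} gives the IPM.

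\section{Overview}\label{sec:overview}

\subsection{Layers}
One \emph{layer} of the data structure handles $m/K$ updates to an $m$-edge graph $G$. It represents $G$ by a shallow forest $T$ together with $O(m/K)$ exceptional edges $D$. The edges of $D$ and the root paths of their endpoints form a core of size $\tilde O(m/K)$, which is the input of the next layer. The time spent in a layer may be polynomial in $K$, since times add across layers. The approximation and the number of changes per update in the core multiply across layers, so they must be polylogarithmic.

\subsection{A Hierarchy without Contraction}
Give every edge a level. At scale $i$, decompose the graph formed by the edges of level at most $i$, measuring vertices by their incident capacity of level at least $i$. Promote every edge that is cut to level $i+1$. A promotion also deletes the edge at the lower scales and raises vertex weights there, but this feedback converges. Nothing is contracted, so the losses of the scales add up.

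The difficulty is running time, because at high scales very little weight is spread over a large graph. We therefore give every edge at least one unit of weight at every scale, and cap every capacity at $K$ units. Each scale is then essentially an unweighted problem of size $Km$. If a capped edge is cut, we move it to $D$. This happens only $m/K$ times, since each such edge accounts for $K$ units of cut capacity.

\subsection{Telescoping the Deterministic Losses}
Our deterministic expander decomposition loses a factor $n^\gamma$ on $n$ vertices, where $\gamma\approx\log\log m/\log K$. Paying this in every layer would cost $m^{\gamma L}$. Instead each vertex carries a \emph{mass}, and a tree node gets the total mass of its cluster. We allow an edge at a vertex of mass $\mu$ to be overestimated by a factor $\mu^\gamma$. To certify a cluster $X$, we first route its weight to its vertices of largest mass $\mu_{\max}$. There are at most $\mu(X)/\mu_{\max}$ of them, so certifying them loses only $(\mu(X)/\mu_{\max})^\gamma$. This is exactly the increase in the allowance, and so the factor $m^\gamma$ is paid once.

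\section{Preliminaries}

Logarithms are base $2$ and numbers have polylogarithmically many bits. For an undirected graph $G$ with capacities $u$, let $\delta_G(S)$ be the capacity of the edges leaving $S$. For a vector $y$ on the vertices, $y(e)$ is the difference across the (arbitrarily oriented) edge $e$, and $\|y\|_G=\sum_eu_e|y(e)|$, with $\infty\cdot0=0$. Parallel edges are allowed, and a \emph{multigraph} has unit capacities. Isolated vertices cost nothing until they are used.

For vertex weights $w\ge0$ put $\sm_w(S)=\min\{w(S),w(V\setminus S)\}$. We call $w$ \emph{$\psi$-linked} in $G$ if $\delta_G(S)\ge\psi\sm_w(S)$ for all $S$. Integrating over level sets shows that then, for every $y$ with $w$-weighted median $\bar y$,
\begin{equation}\label{eq:median}
\sum_vw(v)\,|y(v)-\bar y|\le\|y\|_G/\psi .
\end{equation}
We often view integer weights as a set of \emph{tokens} placed on vertices. Suppose every token of $A$ is assigned to a token of $A'$, each token of $A'$ is used at most $t$ times, and $S$ separates $x$ of the assigned pairs. Looking at the side where $A'$ is lighter gives
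\begin{equation}\label{eq:transfer}
\sm_A(S)\le x+t\cdot\sm_{A'}(S).
\end{equation}

We use four published deterministic algorithms. The last two are needed only for Corollary~\ref{cor:static}.

\begin{fact}\label{fact:tools}
Let $G$ have $n$ vertices and $m$ edges.
\begin{enumerate}
\item \cite{ES81,King99} For positive integer lengths, a shortest-path tree from a source up to distance $R$ can be maintained under deletions and length increases in time $\tilde O((m+n)R+\#\text{updates})$.
\item \cite{LR99,GVY96} For positive lengths $\ell$ and $R>0$, in time $\tilde O(m+n)$ one can partition $V$ into parts of diameter at most $R$, with $O(\log(n+1))\sum_e\ell_e/R$ edges between parts.
\item \cite{She13} Let $M$ be a matrix such that the optimal congestion for every demand $b$ lies in $[\|Mb\|_\infty,q\|Mb\|_\infty]$. Then a demand can be routed with $3/2$ times its optimal congestion in $\tilde O(q^2)$ iterations, each costing $O(m)$ plus a multiplication by $M$ and $M^\top$.
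\item \cite{KP15} For integer capacities and demands, a feasible flow can be rounded to a feasible integral flow of no larger cost in time $\tilde O(m)$.
\end{enumerate}
\end{fact}

\section{Fully-Dynamic Tree Cut Sparsifiers}\label{sec:tree}

\begin{theorem}\label{thm:tree}
Let $G=(V,E,u)$ have at most $m$ edges at all times and capacities in $[1/U,U]$, and let $1\le L\le\log m$. A deterministic algorithm maintains, under edge insertions and deletions, a rooted forest $\T$ with capacities in $(0,\infty]$. It has depth $\log^{O(1)}(mU)$, its nodes include $V$, and for $q=\log^{O(L)}(mU)$:
\begin{enumerate}
\item[(T1)] $\|y\|_G\le\|y\|_\T$ for every vector $y$ on the nodes of $\T$;
\item[(T2)] every $y\in\R^V$ has an extension to the nodes of $\T$ with $\|y\|_\T\le q\|y\|_G$.
\end{enumerate}
The total time for $Q$ updates is $(m+Q)\,m^{O(1/L)}\log^{O(L)}(mU)$.
\end{theorem}

Applying (T1) and (T2) to indicator vectors, and taking the best level set of the extension, shows that $\T$ preserves the minimum cut between any two vertex sets up to a factor $q$.

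In this section $K\ge k\ge\lambda\ge2$ are integer parameters, with $K$ a power of two. They are fixed in Section~\ref{sec:stack}. All graph sizes, total weights and total masses, as well as $K$, $U$ and the inverse sparsity parameters $1/\phi$ and $1/\eta$, are at most $2^{O(\lambda)}$.

\subsection{Static Cuts and Linked Sets}

A \emph{request} is a pair $(A,A')$ of token sets, given by multiplicities. It is answered by a partial matching between them and a path for each matched pair.

\begin{lemma}[Routing]\label{lem:route}
Let $G$ be a multigraph with $n$ vertices and $m$ edges, and let $\beta>0$. We can answer an adaptive sequence of requests in which at most $P$ pairs can be matched in total, and then output a partition of $V$, such that:
\begin{enumerate}
\item every edge lies on $O(\lambda^2\lceil P/\beta\rceil)$ paths;
\item at most $\beta$ edges join different parts;
\item for no request $(A,A')$ does a part contain unmatched tokens of both $A$ and $A'$.
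\end{enumerate}
Each request, and the final partition, takes time $(m+n+P)(1+m/\beta)\lambda^{O(1)}$.
\end{lemma}
\begin{proof}
Write the bound in Fact~\ref{fact:tools}(2) as $c\lambda\sum_e\ell_e/R$. Put $R=1+\lceil2c\lambda m/\beta\rceil$ and $\kappa=\lceil2c\lambda P/\beta\rceil$. An edge that lies on $t$ paths has length $\ell_e=2^{\lfloor t/\kappa\rfloor}$. To answer a request, keep matching unmatched tokens of $A$ and $A'$ along shortest paths of length at most $R$ until this is impossible. We use Fact~\ref{fact:tools}(1) with a source attached to the unmatched tokens of $A$. One pass over $A'$ suffices because distances only grow.

An edge longer than $R$ is never used again, which gives (1). Edge $e$ has contributed at least $\kappa(\ell_e-1)$ to the lengths of the chosen paths, so $\sum_e\ell_e\le m+PR/\kappa$. Fact~\ref{fact:tools}(2) now gives a partition satisfying (2). Unmatched tokens on opposite sides of a request are more than $R$ apart, which gives (3).
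\end{proof}

In the next lemma the loss depends on the number of occupied vertices, not on the number of tokens.

\begin{lemma}[Cut or core]\label{lem:core}
There is a constant $c_0$ with the following property. Let $A$ consist of $N\ge1$ tokens on at most $k^r$ vertices of a multigraph $G$ of size $O(KN)$, and let $0<\phi\le1$. In time $N(K/\phi)^{O(1)}\lambda^{O(r)}$ we can find either
\begin{itemize}
\item a \emph{cut} $S$ with $\delta_G(S)\le\phi N$ and $\sm_A(S)\ge N/4$, or
\item a \emph{core} $A^*\subseteq A$ of at least $N/2$ tokens that is $\phi\lambda^{-c_0r}$-linked in $G$.
\end{itemize}
\end{lemma}
\begin{proof}
We induct on $r$. For $r=0$ return $A$. For $r\ge1$ it suffices to give a \emph{weak} procedure. It finds either $S$ with $\delta_G(S)\le\phi N$ and $\sm_A(S)\ge N/100$, or $0.99N$ tokens that are $\Omega(\phi\lambda^{-3-c_0(r-1)})$-linked.

Indeed, call the weak procedure repeatedly with parameter $\phi/34$, discarding the tokens on the lighter side of each cut. Stop when it finds a linked set or when $N/4$ tokens have been discarded. This takes at most $34$ calls. In the first case we have a core, provided $c_0$ is large. In the second, the union of the lighter sides holds between $N/4$ and $5N/8$ tokens and is the required cut.

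The weak procedure uses Lemma~\ref{lem:route} twice, with $\beta=\phi N$. If one of the two partitions has no part with more than $0.99N$ tokens, some union of its parts is a weak cut and we return it. So assume that they have such parts $V_1$ and $V_2$.

\emph{Groups.} Let $s=\max\{1,\lfloor N/8k\rfloor\}$ and $p=\lfloor N/s\rfloor$, so that $p\le16k$ and $ps\ge N/2$. Sort the tokens by vertex and let $A_1,\dots,A_p$ be consecutive groups of $s$ tokens. Consecutive groups share at most one vertex, so at most $k$ groups occupy more than $k^{r-1}$ vertices. If there is such a group, then $s\ge2$ and $p\ge8k$. We drop these at most $p/8$ groups.

\emph{First use.} Each remaining group plays up to $\rho=\lfloor48\ln N\rfloor+1$ rounds. It keeps a multigraph $W_j$ on its vertices, initially without edges. In a round, recurse on $(W_j,A_j)$ with parameter $1/100$. If this gives a core $A_j^*$, the group stops. If it gives a cut $S$, request a matching in $G$ between the tokens of $A_j$ on the two sides, and add the matched pairs to $W_j$. With $P=\rho N$, Lemma~\ref{lem:route} gives
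\begin{equation}\label{eq:witness}
\sum_j\delta_{W_j}(S)\le O(\lambda^3/\phi)\,\delta_G(S)\qquad\text{for all }S.
\end{equation}

We claim that a group with at most $s/8$ tokens outside $V_1$ finds a core. Each of its cuts has at least $s/8$ tokens of $V_1$ on either side, so each request matches at least $s/8$ pairs. Following \cite{KKOV07}, let every token hold a probability distribution on $A_j$, initially the point mass at itself, and let matched tokens average their distributions. The total entropy never decreases and is at most $s\ln s$.

Consider a round with cut $S$. The total probability that tokens put on the opposite side of $S$ is at most $\delta_{W_j}(S)\le s/100$, since each earlier pair across $S$ raised it by at most $1$. So at most $s/25$ tokens put more than $1/4$ there. Hence at least $s/12$ of the new pairs hold distributions at $\ell_1$-distance at least $1$. By Pinsker's inequality each such pair gains entropy at least $1/4$. Thus at most $48\ln s$ rounds produce a cut, proving the claim.

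\emph{Second use.} For each core $A_j^*$, request a matching between $A$ and $8p$ copies of $A_j^*$. Here $P=pN$. Return the set $A^*$ of tokens of $A$ in $V_2$.

Call $j$ \emph{good} if $A_j$ was not dropped, has at most $s/8$ tokens outside $V_1$, and has at most $s/4$ tokens outside $V_2$. The three conditions fail for at most $p/8$, $0.16p$ and $0.08p$ groups, so at least $p/2$ groups are good. For good $j$, the part $V_2$ contains at least $8p\cdot s/4\ge N$ copies of tokens of $A_j^*$. Hence the $j$th request matches all of $A^*$. If $S$ separates $x_j$ of its pairs, then \eqref{eq:transfer} gives
\[
\sm_{A^*}(S)\le x_j+8p\cdot100\lambda^{c_0(r-1)}\,\delta_{W_j}(S).
\]
Average this over the good $j$, using \eqref{eq:witness} and $\sum_jx_j\le O(p\lambda^2/\phi)\delta_G(S)$. This shows that $A^*$ is linked as required.

\emph{Time.} The work outside recursive calls is $N(K/\phi)^{O(1)}$. The recursive calls have parameter $1/100$, have size $O(\lambda)$ per token, and contain at most $34\rho N=O(\lambda N)$ tokens in total.
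\end{proof}

Define $\gamma=c_0\log_k\lambda$, and note that $\gamma\le c_0$.

\begin{lemma}[Routing to centers]\label{lem:centers}
Let $G$ be a multigraph on $X$ with integer weights $w\ge1$ satisfying $\deg\le Kw$. Let $N=w(X)$, $\emptyset\ne Z\subseteq X$ and $0<\phi\le1$. In time $N(K/\phi)^{O(1)}|Z|^{O(\gamma)}$ we can find one of:
\begin{enumerate}
\item[(a)] $S$ with $\delta_G(S)\le\phi N$ and $\sm_w(S)\ge N/16$;
\item[(b)] $S\subseteq X\setminus Z$ with $\delta_G(S)\le\phi N$ and $w(S)\ge N/2$;
\item[(c)] weights $a\le w$ with $a(X)\ge N/4$ that are $\psi$-linked, where $\psi=\phi\lambda^{-O(1)}|Z|^{-\gamma}\le\phi$.
\end{enumerate}
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:route} with $\beta=\phi N$ and $P=N$ to one request, matching $w$ to $N+1$ tokens on every vertex of $Z$. Let $\kappa=O(\lambda^2/\phi)$, $\kappa\ge1/\phi$, bound the number of paths on an edge. If fewer than $N/2$ tokens are matched, the union of the parts avoiding $Z$ satisfies (b).

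Otherwise let $A$ be the matched tokens, and move each to its partner to obtain $\tilde A$. Apply Lemma~\ref{lem:core} to $\tilde A$ with parameter $1/(8\kappa)$ and $r=\lceil\log_k|Z|\rceil$. Note that $\lambda^{c_0r}\le\lambda^{c_0}|Z|^\gamma$. A cut $S$ has $\delta_G(S)\le|A|/(8\kappa)\le\phi N$, and by \eqref{eq:transfer} it has $\sm_A(S)\ge|A|/4-\kappa\delta_G(S)\ge N/16$. This is (a). For a core, move its tokens back to obtain $a$. Then \eqref{eq:transfer} gives $\sm_a(S)\le(\kappa+8\kappa\lambda^{c_0r})\delta_G(S)$, which is (c).
\end{proof}

\subsection{Decremental Expander Decompositions with Masses}

Every vertex now has a fixed \emph{mass} $\mu(v)\in\{1,2,4,\dots\}$. Write $\mu(X)$ for the total mass of $X$ and $\mu_{\max}(X)$ for its largest mass.

\begin{theorem}\label{thm:decomp}
Let $G$ be an $n$-vertex multigraph with masses and integer weights $w\ge1$ satisfying $\deg\le Kw$, and let $0<\eta\le1$. Under edge deletions and weight increases, we can maintain a partition of $V$ into clusters that changes only by splits. A split \emph{cuts}, that is deletes, the edges between the two pieces. With $W$ the current total weight:
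\begin{enumerate}
\item at all times, at most $\eta W$ edges have been cut;
\item after each update, for every cluster $X$ the weights $w|_X$ are $\psi_X$-linked in $G[X]$, where $\psi_X=\eta\lambda^{-O(1)}\bigl(\mu_{\max}(X)/\mu(X)\bigr)^\gamma$;
\item the total time is $W(K/\eta)^{O(1)}n^{O(\gamma)}$.
\end{enumerate}
\end{theorem}

The dynamic part uses the following procedure, which is a push-relabel method \cite{GT88} stated only in terms of labels. Deletions do no harm because they can only lower its energy.

\begin{lemma}[Flow or cut]\label{lem:flowcut}
Let $G$ be a multigraph with fixed weights $w^0\ge1$ satisfying $\deg\le Kw^0$. Let $0<\eps\le1$ and $b\in\R^V$. Between runs, edges may be deleted and entries of $b$ may increase. There is a procedure each of whose runs either
\begin{itemize}
\item outputs a nonempty $S$ with $\delta_G(S)\le b(S)$ and removes $S$ from $G$, or
\item \emph{rests}, in which case $b(S)\le\delta_G(S)+3\eps w^0(S)$ for all $S$.
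\end{itemize}
Its total time is $(w^0(V)+b^++\#\text{updates})(K/\eps)^{O(1)}$, where $b^+$ is the sum over $v$ of the largest value taken by $\max\{b(v),0\}$.
\end{lemma}
\begin{proof}
Let $R=\lceil K/\eps\rceil$ and $J=\lceil R\log w^0(V)\rceil+3$. Keep labels $x_v\in\{0,\dots,JR\}$, initially $0$. An edge $vv'$ carries flow $\sigma(x_v-x_{v'})$ out of $v$, where $\sigma(t)$ is $t/R$ clipped to $[-1,1]$. Let $\ex(v)$ be $b(v)-2\eps w^0(v)$ minus the net flow out of $v$. Repeat the first rule that applies.
\begin{enumerate}
\item If some $v$ has $x_v>0$ and $\ex(v)<-\eps w^0(v)$, decrement $x_v$.
\item If some $v$ has $\ex(v)>\eps w^0(v)$, increment $x_v$ if $x_v<JR$, and otherwise output a set as described below.
\item Rest.
\end{enumerate}
At rest, summing $\ex(v)\le\eps w^0(v)$ over $S$ gives the stated inequality.

To output a set, let $S_j=\{v:x_v\ge(J-j)R\}$. As $S_0\neq\emptyset$ and $(1+1/R)^R\ge2$, some $j\le J-2$ has $w^0(S_{j+1})\le(1+1/R)w^0(S_j)$. Every edge leaving $S_j$ carries nonnegative flow outwards. This flow equals $1$ unless the edge ends in $S_{j+1}\setminus S_j$, and at most $Kw^0(S_j)/R\le\eps w^0(S_j)$ edges end there. Rule 1 does not apply, so $\ex(S_j)\ge-\eps w^0(S_j)$. Adding up gives $b(S_j)\ge\delta_G(S_j)$, and we output $S_j$. With vertices bucketed by label, finding it takes time $O(JR+|S_j|)$.

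For the running time let $\Sigma(t)=\int_0^t\sigma\ge0$ and
\[
\mathcal E=\sum_{vv'\in E}\Sigma(x_v-x_{v'})-\sum_v\bigl(b(v)-2\eps w^0(v)\bigr)x_v .
\]
Its derivative in $x_v$ is $-\ex(v)$, and its second derivative is at most $\deg(v)/R\le\eps w^0(v)$. So a label change at $v$ lowers $\mathcal E$ by at least $\eps w^0(v)/2$, and it takes time $O(Kw^0(v))$. Initially $\mathcal E=0$, and always $\mathcal E\ge-JRb^+$. Updates never raise $\mathcal E$, and removals of vertices raise it by at most $JRb^+$ in total.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:decomp}]
Let $\phi=\eta/(c\lambda)$ for a large constant $c$. To \emph{start} a cluster $X$, apply Lemma~\ref{lem:centers} to $G[X]$ with $Z=\{v\in X:\mu(v)=\mu_{\max}(X)\}$. In cases (a) and (b), split $X$ along $S$ and start both pieces. In case (c) an \emph{epoch} of $X$ begins. Initially we start $V$.

\emph{An epoch.} Let $X_0$, $w^0$ and $N=w^0(X_0)$ describe the cluster when the epoch begins. Let $a,\psi$ be as in (c), and let $X$ denote the current cluster. The epoch ends, and $X$ is started again, as soon as
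\begin{enumerate}
\item[(i)] the weight added to $X$ during the epoch reaches $N$, or
\item[(ii)] more than $\psi N/64$ edges of $G[X]$ have been deleted or cut, or
\item[(iii)] $\mu(X)\le\mu(X_0)/2$.
\end{enumerate}
Until then we run two instances of Lemma~\ref{lem:flowcut} with $\eps=\psi/390$ until both rest. The event that ends the epoch is not passed to them.

The first instance prunes $a$. Its graph $G'$ is initially $G[X_0]$ and loses every edge that is deleted or cut from $G[X]$. Let $\del(v)$ be the number of edges at $v$ that were initially in $G'$ and no longer are. The instance uses $b=\del-\psi a/2$. Its outputs are removed only from $G'$. Let $a'$ equal $a$ on $V(G')$ and $0$ elsewhere.

A deletion raises $\del(V(G'))$ by at most $2$. An output $S$ changes it by $\delta_{G'}(S)-\del(S)\le-\psi a(S)/2$. By (ii), the outputs therefore have total $a$-weight at most $N/16$.

The second instance runs on $G[X]$ with $b=\phi(w-32a')$, which only increases. When it outputs $S$, we split $S$ off and start it, and the epoch continues on $X\setminus S$. We have $0\le\delta_{G[X]}(S)\le\phi(w(S)-32a'(S))$. By (i), these outputs have total weight at most $2N$, and hence total $a'$-weight at most $N/16$. So $w(X\setminus S)\ge a'(X\setminus S)\ge N/8\ge w(S)/16$. Thus here, as in case (a),
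\begin{equation}\label{eq:split}
\delta_{G[X]}(S)\le16\phi\min\{w(S),w(X\setminus S)\}.
\end{equation}

\emph{Linkedness.} Suppose both instances rest. Let $S\subseteq X$ be the side of a cut with $a'(S)\le a'(X)/2$. Put $S'=S\cap V(G')$ and $\delta=\delta_{G[X]}(S)$, and note that $\delta_{G'}(S')\le\delta$. By (c) and the first instance,
\[
\psi a'(S)\le\delta_{G'}(S')+\del(S')\le2\delta+\psi a'(S)/2+3\eps w(S).
\]
So $a'(S)\le(4\delta+6\eps w(S))/\psi$. By the second instance,
\[
w(S)\le32a'(S)+(\delta+3\eps w(S))/\phi\le(129\delta+195\eps w(S))/\psi .
\]
Hence $w(S)\le258\delta/\psi$. By (iii), $|Z|\le\mu(X_0)/\mu_{\max}(X_0)\le2\mu(X)/\mu_{\max}(X)$. This proves (2).

\emph{Cut edges.} The potential $\sum_Xw(X)\log w(X)$ gains $O(\lambda)$ per unit of weight, and at a split it loses at least the weight of the lighter piece. So the lighter pieces of all splits have total weight $O(\lambda W)$. In case (b), $\mu_{\max}$ at least halves for the vertices of $S$, so these sets also have total weight $O(\lambda W)$. With \eqref{eq:split} this proves (1).

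\emph{Time.} Starting $X$, including its epoch, costs $w(X)(K/\eta)^{O(1)}n^{O(\gamma)}$. So we bound the total weight of all started clusters. By the previous paragraph, pieces started after splits weigh $O(\lambda W)$. Restarts of type (i) weigh $O(W)$. Restarts of type (iii) weigh $O(\lambda W)$, since a vertex takes part in $O(\lambda)$ of them. Restarts of type (ii) weigh $O(1/\psi)\le\lambda^{O(1)}n^\gamma/\eta$ per deleted or cut edge, and there are at most $KW$ edges.
\end{proof}

\subsection{One Layer}\label{sec:layer}

The mass $\mu(e)$ of an edge is the larger mass of its two ends. We use the discounted norm
\[
\|y\|_{G,\mu}=\sum_eu_e\,\mu(e)^{-\gamma}\,|y(e)|.
\]
Suppose we have a rooted forest $T$, an edge set $D$, and a set of \emph{terminals} containing the ends of $D$. A node is \emph{marked} if its subtree contains a terminal, and an edge of $T$ is marked if its lower end is. The \emph{core graph} consists of $D$ and the marked edges. Changing the capacity of an edge counts as replacing it.

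\begin{lemma}[Layer]\label{lem:layer}
There is $\Lambda=\lambda^{O(1)}$ with the following property. Let $G$ have masses, at most $m$ edges initially, and capacities that are powers of two in $[1/U,U]$, with $U$ a power of two. Under at most $m/K$ edge insertions and deletions, we can maintain $D\subseteq E(G)$, terminals, and a forest $T$ of depth $O(\lambda)$ with masses, containing $V(G)$ as childless nodes, such that:
\begin{enumerate}
\item every $e\in E(G)\setminus D$ has a path in $T$ between its ends, and the edges whose path uses $a\in E(T)$ have total capacity at most $u_a$;
\item every $y\in\R^{V(G)}$ extends to $T$ so that $\|y\|_{T,\mu}+\|y\|_{D,\mu}\le\Lambda\|y\|_{G,\mu}$;
\item the core graph undergoes at most $\Lambda m/K$ edge insertions and deletions, its initial edges included, and there are no terminals if $m<K$;
\item the capacities of $T$ are powers of two in $[1/(KU),48mU]$, and if the non-isolated vertices of $G$ always have total mass at most $M$, those of the core graph have total mass at most $\Lambda M$.
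\end{enumerate}
The total time is $mK^{O(1)}m^{O(\gamma)}$. This includes listing all changes to $T$ and to the paths in (1).
\end{lemma}

\paragraph{The Algorithm.}
Let $V_0$ be the set of initially non-isolated vertices. All other vertices are single-node trees. Inserted edges go into $D$. A vertex becomes a terminal, permanently, when an edge at it enters $D$.

The \emph{scales} are $i=0,\dots,h$, where $h=\log(KU^2)$, and scale $i$ has unit $\theta_i=U2^{-i}$. Each initial edge has a nondecreasing \emph{level} $\ell(e)$, starting at $\log(U/u_e)$. The multigraph $H_i$ on $V_0$ has
\[
c_i(e)=\min\{K,\,u_e/\theta_i\}
\]
copies of each current edge $e\notin D$ with $\ell(e)\le i$. Its weights are
\[
w_i(v)=K\cdot[v\text{ is a terminal}]+\sum_{e\ni v}\omega_i(e),\qquad
\omega_i(e)=\begin{cases}\max\{1,u_e/\theta_i\}&\text{if }\ell(e)\ge i,\\1&\text{otherwise.}\end{cases}
\]
The sum runs over all initial edges, including those since deleted or moved to $D$. So $H_i$ only loses edges, $w_i$ only grows, $\deg_{H_i}\le Kw_i$, and $\theta_iw_i\le\theta_{i-1}w_{i-1}$.

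Run Theorem~\ref{thm:decomp} on every $H_i$ with $\eta=1/(8h+40)$. Handle the edges that are cut one at a time, as follows. Suppose scale $i$ has cut $e$, and still $e\notin D$ and $\ell(e)\le i$.
\begin{itemize}
\item If $c_i(e)=K$, move $e$ to $D$.
\item Otherwise \emph{promote} it by setting $\ell(e)=i+1$.
\end{itemize}
Pass the resulting deletions and weight increases to all scales. Since $c_h\equiv K$, no level exceeds $h$, and always $\omega_i\le K$. The process stops because an edge is cut at most once per scale. The clusters of scale $i$ are then the connected components of $H_i$, so they refine those of scale $i+1$.

The forest $T$ has a node for every cluster of every scale, with parents given by containment. Below scale $0$ are the vertices of $V_0$. The node of $X$ has mass $\hat\mu(X)$, which is $\mu(X)$ rounded up to a power of two. When a cluster splits, at most one piece has the same $\hat\mu$. That piece keeps the node, and any other piece gets a new node. A vertex \emph{moves} when one of its ancestors is replaced. This happens $O(\lambda)$ times per scale.

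The edge from a node $Y$ to its parent of scale $i$ has as capacity a power of two in $[\theta_iw_i(Y),8\theta_iw_i(Y)]$. When the edge is created, and whenever this condition fails, we \emph{reset} the capacity to lie in $[2\theta_iw_i(Y),4\theta_iw_i(Y))$.

\paragraph{Analysis.} We first show that the feedback between scales converges.

\begin{claim}\label{clm:feedback}
Always $w_i(V_0)\le6m$ for all $i$, and fewer than $m/K$ initial edges enter $D$.
\end{claim}
\begin{proof}
Let $W=\max_iw_i(V_0)$. So far each scale has cut at most $\eta W$ unit edges. An initial edge entering $D$ accounts for $K$ of these, so there are at most $(h+1)\eta W/K$ such edges. Terminals therefore contribute at most $2(h+1)\eta W+2m$ to $w_i(V_0)$.

If $\omega_i(e)>1$, then $e$ was last promoted by a scale $p\ge i-1$, and $\omega_i(e)=2^{i-p}c_p(e)$. These edges contribute at most $2\sum_{p\ge i-1}2^{i-p}\eta W\le8\eta W$. The other edges contribute at most $2m$. Hence $W\le4m+(2h+10)\eta W=4m+W/4$. Thus $W\le6m$ and $(h+1)\eta W/K<m/K$.
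\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:layer}]
(1) The ends of $e\notin D$ share a cluster at scale $\ell(e)$. Suppose its path uses the edge from $Y$ to a parent of scale $i$. Then $e$ has an end in $Y$ and $\ell(e)\ge i$, so $u_e\le\theta_i\omega_i(e)$. These terms sum to at most $\theta_iw_i(Y)$.

(2) For a cluster $X$ of scale $i$, let $y(X)$ be a $w_i$-weighted median of $y$ on $X$, and put
\[
\sigma(X)=\hat\mu(X)^{-\gamma}\,\theta_i\sum_{v\in X}w_i(v)\,|y(v)-y(X)|.
\]
By \eqref{eq:median}, Theorem~\ref{thm:decomp}(2) and $\theta_ic_i(e)\le u_e$,
\[
\sigma(X)\le\lambda^{O(1)}\mu_{\max}(X)^{-\gamma}\|y\|_{G[X]}\le\lambda^{O(1)}\|y\|_{G[X],\mu}.
\]
This is the step where the deterministic loss cancels. The edge from a child $Y$ to $X$ has mass $\hat\mu(X)\ge\hat\mu(Y)$. Its contribution to $\|y\|_{T,\mu}$ is at most
\[
8\hat\mu(X)^{-\gamma}\,\theta_i\sum_{v\in Y}w_i(v)\bigl(|y(v)-y(X)|+|y(v)-y(Y)|\bigr).
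\]
The first terms sum to $8\sigma(X)$ over the children of $X$. The second terms vanish if $Y$ is a vertex, and otherwise are at most $8\sigma(Y)$ because $\theta_iw_i\le\theta_{i-1}w_{i-1}$. There are $O(\lambda)$ scales, so $\|y\|_{T,\mu}\le16\sum_X\sigma(X)\le\lambda^{O(1)}\|y\|_{G,\mu}$. Also $\|y\|_{D,\mu}\le\|y\|_{G,\mu}$.

(3) By Claim~\ref{clm:feedback}, at most $2m/K$ edges ever enter $D$, and none do if $m<K$. The marked edges are the root paths of the $O(m/K)$ terminals. Apart from capacities, such a path changes only when its terminal moves. This accounts for $O(\lambda^3m/K)$ changes.

It remains to count resets. The quantity $w_i(Y)$ changes only when weight is added or a vertex moves out of $Y$. So its total variation, summed over all edges of $T$, is $O(\lambda^2m)$. Between consecutive resets of an edge it doubles or halves. Therefore
\begin{equation}\label{eq:resets}
\sum_{\text{resets of existing edges}}w_i(Y)=O(\lambda^2m).
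\end{equation}
A marked edge has $w_i(Y)\ge K$, so marked edges are reset $O(\lambda^2m/K)$ times.

(4) The capacity range follows from Claim~\ref{clm:feedback}. The nodes of each scale have total mass at most $2M$. The vertices of $G$ that are non-isolated in the core graph lie in $V_0$ or are non-isolated in $G$, so they have total mass at most $2M$.

For the running time, a move of $v$ changes $O(1)$ parent pointers and the paths of $\deg(v)$ edges. A reset affects the paths of at most $w_i(Y)$ edges, which is paid for by \eqref{eq:resets}. The decompositions dominate the cost.
\end{proof}

\subsection{Stacking the Layers}\label{sec:stack}

\begin{proof}[Proof of Theorem~\ref{thm:tree}]
We may assume that $m$ exceeds a large constant. Round $U$ and all capacities up to powers of two, which costs a factor $2$ in $q$. Set
\[
\lambda=\lceil\log^3(mU)\rceil,\qquad k=\lceil\lambda m^{1/L}\rceil,\qquad K\in[\Lambda k,2\Lambda k),\qquad m_j=m(\Lambda/K)^j .
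\]
The last layer is the first index $j$ with $m_j<K$, which is at most $L$.

Let $G_0=G$, with all masses $1$. Layer $j$ runs Lemma~\ref{lem:layer} on $G_j$ with size bound $m_j$ and maintains $T_j$ and $D_j$. Whenever a node becomes marked, it gets a fresh \emph{copy} of the same mass. The graph $G_{j+1}$ is the core graph of layer $j$, placed on the copies. A copy that is no longer needed becomes an isolated vertex. Changes are passed on with deletions first. When layer $j$ has received more than $m_j/K$ updates since it was built, we rebuild it and all later layers.

By Lemma~\ref{lem:layer}(3), $G_j$ has at most $m_j$ edges, and the last layer has no marked nodes. By (4), total masses are at most $M=2m\Lambda^{L+1}$. All masses and capacities are $2^{\pm O(\log^2(mU))}$, so our assumption on $\lambda$ holds. Since $k\ge\lambda$ and $k\ge m^{1/L}$, we have $M^\gamma=\lambda^{c_0\log_kM}=\lambda^{O(L)}$.

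The forest $\T$ consists of all nodes of all $T_j$. An unmarked node keeps its parent edge from $T_j$. A marked node is attached below its copy by an edge of capacity $\infty$. The depth is $O(L\lambda)$.

Let $R_j$ be the set of unmarked edges of $T_j$. If $y$ agrees on nodes and their copies, then $\|y\|_\T=\sum_j\|y\|_{R_j}$, and Lemma~\ref{lem:layer}(1) gives
\begin{equation}\label{eq:chain}
\|y\|_{G_j}\le\|y\|_{T_j}+\|y\|_{D_j}=\|y\|_{R_j}+\|y\|_{G_{j+1}}\le\|y\|_\T ,
\end{equation}
where the last inequality follows by downward induction on $j$. For any other $y$ we have $\|y\|_\T=\infty$. This proves (T1).

For (T2), extend $y$ layer by layer using Lemma~\ref{lem:layer}(2), giving each copy the value of its original. Then $\|y\|_{R_j,\mu}+\|y\|_{G_{j+1},\mu}\le\Lambda\|y\|_{G_j,\mu}$ for every $j$. Hence
\[
\|y\|_\T\le M^\gamma\sum_j\|y\|_{R_j,\mu}\le M^\gamma\Lambda^{L+1}\|y\|_G=\lambda^{O(L)}\|y\|_G .
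\]

Layer $0$ is built at most $1+QK/m$ times. Between two builds of layer $j$, layer $j+1$ receives at most $m_{j+1}$ updates, so it is built at most $K+1$ times. As $(K+1)^jm_j\le(2\Lambda)^jm$, the total time is $(m+Q)(2\Lambda)^LK^{O(1)}m^{O(\gamma)}=(m+Q)m^{O(1/L)}\lambda^{O(L)}$.
\end{proof}

\section{Dynamic Min-Ratio Cut}\label{sec:ratio}

\begin{theorem}\label{thm:ratio}
Let $G,L,q$ be as in Theorem~\ref{thm:tree}, with capacities that are powers of two, and let $0<\tau\le1$. A deterministic data structure stores $y\in\R^V$ and $g,d\in\R^V$ with $g,d\perp\one$, and supports the following operations.
\begin{itemize}
\item Insert or delete an edge. Add a multiple of $\one_v-\one_{v'}$ to $g$ or $d$. Read $y(v)$ or $\langle d,y\rangle$.
\item \textsc{Query}, for connected $G$. For an implicit set $S$, return $g(S)$ and a power of two $\bar u\ge\delta_G(S)$ such that $|g(S')|\le q\,(|g(S)|/\bar u)\,\delta_G(S')$ for all $S'\subseteq V$.
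\item \textsc{Toggle}$(\xi)$, directly after a query and with $|\xi|\le1/\bar u$. Add $\xi\one_S$ to $y$.
\end{itemize}
It also keeps explicit values $\hat y(e)$ with $u_e|\hat y(e)-y(e)|\le\tau$ for all edges, and lists their changes. The total time for $Q$ operations is $(m+Q)\tau^{-1}m^{O(1/L)}\log^{O(L)}(mU)$.
\end{theorem}

\subsection{Finding and Toggling Cuts}

For an edge $a$ of $\T$, let $S_a$ be the set of vertices of $V$ below it. We maintain $g(S_a)$ and $d(S_a)$, and a heap of the finite edges ordered by $|g(S_a)|/u_a$. Changing an entry of $g$ or $d$, or a parent pointer, affects only $O(1)$ root paths. So each such change takes $\lambda^{O(1)}$ time.

A query returns $S=S_a$ and $\bar u=u_a$ for the top edge $a$ of the heap. By (T1), $\bar u\ge\delta_G(S)$. Given $S'$, let $y'$ be the extension of $\one_{S'}$ from (T2), and orient tree edges upwards. By (T1), $V$ lies in a single tree of $\T$. Since $g\perp\one$,
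\[
|g(S')|=\Bigl|\sum_{a'}g(S_{a'})\,y'(a')\Bigr|\le\frac{|g(S)|}{\bar u}\|y'\|_\T\le q\,\frac{|g(S)|}{\bar u}\,\delta_G(S').
\]

We keep a potential $y(x)$ on every node $x$ of $\T$, represented as the sum of offsets on its root path. When a parent pointer changes, we adjust one offset so that no potential changes. A new copy gets the potential of its original, and any other new node gets $0$. A toggle adds $\xi$ to the offset at the lower end of $a$, and adds $\xi d(S)$ to $\langle d,y\rangle$. Nodes thus always agree with their copies. By \eqref{eq:chain}, the change $\Delta$ made by a toggle satisfies
\begin{equation}\label{eq:move}
\|\Delta\|_{T_j}\le\|\Delta\|_\T\le1\qquad\text{for every layer }j.
\end{equation}

\subsection{Detecting Potential Changes}

Let $b=O(\lambda)$ bound the number of edges on a path in any $T_j$, and put $\tau_j=\tau(3b)^{-j}$. To \emph{publish} an edge is to set $\hat y$ to its current true potential difference. We keep the error at most $\tau_j/u_e$ for $e\in E(G_j)$, and at most $\tau_{j+1}/u_a$ for $a\in E(T_j)$. Layers are processed from last to first, with these rules.
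\begin{itemize}
\item Every edge is published when it is created, and when it enters or leaves the core graph.
\item An edge of the core graph is published whenever its image in $G_{j+1}$ is.
\item An unmarked edge of $T_j$ is published when it is toggled. Nothing else changes its difference.
\item An edge $e\in E(G_j)\setminus D_j$ is published when its path in $T_j$ is set or changed. It is also published when, for some $a$ on the path, $\hat y(a)$ is more than $\tau_{j+1}/u_e$ away from its value at the last publication of $e$.
\end{itemize}
Each tree edge stores the thresholds of the last rule in a search tree.

Only the last rule needs an error bound. Since $u_a\ge u_e$, each $y(a)$ on the path has moved by at most $3\tau_{j+1}/u_e$ since $e$ was last published. So $y(e)$ has moved by at most $\tau_j/u_e$.

Publications caused by structural changes are covered by the running time of Theorem~\ref{thm:tree}, up to a factor $\lambda^{O(1)}$. To count the others, note that when $\hat y(a)$ changes by $t$, we can credit $u_et/\tau_{j+1}$ to each edge $e$ whose path uses $a$. By Lemma~\ref{lem:layer}(1) this is at most $u_at/\tau_{j+1}$ in total. A threshold of $e$ fires only after $e$ has collected one credit. The total variation of $\hat y(a)$ is at most that of $y(a)$, so by \eqref{eq:move} at most $Q/\tau_{j+1}=Q\tau^{-1}\lambda^{O(L)}$ thresholds fire in layer $j$. Each causes at most $O(L)$ publications through the second rule, and each publication costs $\lambda^{O(1)}$. This proves Theorem~\ref{thm:ratio}.\qed

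\section{The Dual Interior Point Method}\label{sec:ipm}

This section follows the method of \cite{source}. We give a short complete version, organized in phases, that fits the interface of Theorem~\ref{thm:ratio}.

\subsection{Reduction to Transshipment}

Let $\beta=mCU$. We may assume that $F$ is an integer with $|F|\le\beta$, that the demands sum to zero and have $\ell_1$-norm at most $2mU$, and that no vertex is isolated. A deletion is treated as a capacity decrease to $0$. Demands denote net outflow.

Replace each edge $e=(v,v')$ by a node $x_e$ with demand $-u_e$ and two uncapacitated arcs: $(v,x_e)$ of cost $c_e$, and $(v',x_e)$ of cost $0$. Add $u_e$ to the demand of $v'$. Flow $f_e$ on $e$ corresponds to flows $f_e$ and $u_e-f_e$ on these arcs. Finally add a node $o$, with arcs of cost $4\beta$ to and from every other node.

An integral flow with total amount $t\ge1$ on the arcs at $o$ costs at least $4\beta t-C(mU+t)>F$. So the answer is ``yes'' exactly when the integer
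\[
\mathrm{OPT}=\min\{c^\top f:\ B^\top f=d,\ f\ge0\}
\]
is at most $F$. Here $B$ is the incidence matrix of the new instance and $d$ is its demand. From now on $m$ denotes its number of arcs.

For potentials $y$, define the slacks $s=c-By$ and the residual $r=F+1-\langle d,y\rangle$. We keep $s>0$. Then $\langle d,y\rangle\le\mathrm{OPT}$, and the arcs at $o$ ensure that $s\le9\beta$. We begin with $y(x_e)=C+1$ and $y=0$ elsewhere, so that $s\ge1$ and $r\le4\beta$.

A cost increase raises one slack. Lowering $u_e$ by $t$ lowers $r$ by $t\,s_{(v',x_e)}>0$ and changes two entries of $d$.

\subsection{The Algorithm and its Analysis}

Let $\alpha=1/(16\lceil\log(16\beta)\rceil)$, so that $s_e^\alpha\le2$. For a parameter $\nu>0$ define
\[
\Psi=\sum_es_e^{-\alpha},\qquad\Phi=\frac r\nu+\frac\Psi\alpha,\qquad\nabla\Phi=B^\top s^{-1-\alpha}-\frac d\nu .
\]
Updates to the input never increase $\Phi$.

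We run Theorem~\ref{thm:ratio} on the underlying undirected graph, which is connected. Let $\tau$ be the largest power of two that is at most $1/(200q)$. To \emph{refresh} an arc, we record its current slack $\tilde s_e$ and compute a dyadic number $z_e\in(1\pm\tau)\tilde s_e^{-1-\alpha}$. We then reinsert the arc with a power-of-two capacity $u_e\in[z_e,2z_e]$; from here on $u$ denotes these capacities. Throughout we maintain $g=B^\top z-d/\nu$.

Initially we refresh all arcs and start a phase. Then, and after each update, we repeat the following steps.
\begin{enumerate}
\item If $r<1$, answer ``no'' now and after all later updates.
\item If $r\le4m\nu$, start a new \emph{phase}: let $\nu$ be the power of two with $8m\nu<r\le16m\nu$.
\item While some arc has had its cost changed, or has $u_e|c_e-\hat y(e)-\tilde s_e|\ge2\tau$, refresh it.
\item Call \textsc{Query}. If $|g(S)|/\bar u\le1/(4q)$, answer ``yes'' and wait for the next update. Otherwise call \textsc{Toggle}$(-\operatorname{sign}(g(S))\,\tau/\bar u)$.
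\end{enumerate}

\begin{lemma}\label{lem:progress}
After step 3, and along the whole segment traversed by a toggle, we have $s>0$ and $|s_e^{-1-\alpha}-z_e|\le25\tau z_e$ for all $e$. Each toggle lowers $\Phi$ by at least $25\tau^2$.
\end{lemma}
\begin{proof}
After step 3, $u_e|s_e-\tilde s_e|\le3\tau$. The change $\Delta$ made by a toggle has $\sum_eu_e|\Delta(e)|\le\tau$. So on the segment, $|s_e-\tilde s_e|\le4\tau/z_e\le9\tau\tilde s_e$, using $\tilde s_e^\alpha\le2$. Since $\tau\le1/200$, this gives the first claim. At every point of the segment,
\[
\langle\nabla\Phi,\Delta\rangle\le\langle g,\Delta\rangle+25\tau\sum_ez_e|\Delta(e)|\le-\frac\tau{4q}+25\tau^2\le-25\tau^2.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:barrier}
There are at most $1/(16\alpha)$ phases, and $\Psi\le2m$ whenever $r\ge1$.
\end{lemma}
\begin{proof}
The residual is at least $1$ at the start of each phase, and more than halves from one start to the next. This bounds the number of phases. Within a phase $\Phi$ does not increase, and $r/\nu\le16m$ at its start. So while $r\ge1$, the value $\Psi$ exceeds its value at the start of the phase by at most $16\alpha m$. Initially $\Psi\le m$.
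\end{proof}

\begin{lemma}\label{lem:cert}
Suppose the algorithm answers ``yes''. Then $g$ can be routed with congestion at most $1/4$ for the capacities $u$. If $B^\top x=g$ and $|x|\le3u/8$, then $f=\nu(z-x)$ is a feasible flow of cost less than $F+1$.
\end{lemma}
\begin{proof}
The query guarantees $|g(S')|\le\delta_G(S')/4$ for all $S'$, so the first claim is the max-flow min-cut theorem. Next, $B^\top f=\nu(B^\top z-g)=d$. We have $|x|\le3z/4$, and $z\le\frac87s^{-1-\alpha}$ by Lemma~\ref{lem:progress}. Hence $0\le f\le2\nu s^{-1-\alpha}$. By Lemma~\ref{lem:barrier} and step 2,
\[
c^\top f=\langle d,y\rangle+s^\top f\le\langle d,y\rangle+2\nu\Psi\le\langle d,y\rangle+4m\nu<\langle d,y\rangle+r=F+1.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
A ``yes'' is correct by Lemma~\ref{lem:cert} and the integrality of OPT. A ``no'' is correct because $r<1$ implies $\mathrm{OPT}\ge\langle d,y\rangle>F$, and later updates only lower $r$.

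By Lemma~\ref{lem:barrier}, all refreshed slacks lie in $[(2m)^{-1/\alpha},9\beta]$. So the capacities lie in a range $2^{\pm\log^{O(1)}m}$ that is known in advance, and $q=\log^{O(L)}m$.

In each phase $\Phi$ starts at $O(m/\alpha)$ and is nonnegative while $r\ge1$. By Lemma~\ref{lem:progress} there are therefore $O(m/(\alpha\tau)^2)$ toggles in total. Unless its cost has changed, an arc is refreshed only after $u_ey(e)$ has moved by at least $\tau$. A toggle causes total movement at most $\tau$, so there are no more such refreshes than toggles. Starting a phase takes $O(m)$ operations to update $g$.

Thus we make $O(Q)+m\log^{O(L)}m$ operations. By Theorem~\ref{thm:ratio} they take total time $(m+Q)m^{O(1/L)}\log^{O(L)}m$. Choose $L=\lceil\sqrt{\log m/\log\log m}\rceil$.
\end{proof}

\subsection{Extracting a Flow}\label{sec:extract}

\begin{proof}[Proof of Corollary~\ref{cor:static}]
Find the optimal cost by binary search using Theorem~\ref{thm:main}. Then run the algorithm with $F$ equal to this cost, so that it answers ``yes''. Let $M$ have a row $\one_{S_a}^\top/u_a$ for each finite edge $a$ of $\T$. By (T1) and the query inequality of Section~\ref{sec:ratio}, which holds for every demand, $M$ satisfies the hypothesis of Fact~\ref{fact:tools}(3). It has $\tilde O(m)$ nonzero entries. So in time $\tilde O(q^2m)$ we find $x$ with $B^\top x=g$ and $|x|\le3u/8$.

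Lemma~\ref{lem:cert} turns $x$ into a feasible flow of cost less than $F+1$. Fact~\ref{fact:tools}(4) rounds this to an integral flow of cost at most $F$. That flow avoids the node $o$, so it corresponds to an optimal flow in the input graph.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{det23} J. van den Brand, L. Chen, R. Kyng, Y. P. Liu, R. Peng, M. Probst Gutenberg, S. Sachdeva, A. Sidford. A deterministic almost-linear time algorithm for minimum-cost flow. FOCS 2023.
\bibitem{source} J. van den Brand, L. Chen, R. Kyng, Y. P. Liu, S. Meierhans, M. Probst Gutenberg, S. Sachdeva. Almost-linear time algorithms for decremental graphs: min-cost flow and more via duality. FOCS 2024; arXiv:2407.10830.
\bibitem{CS20} Y.-J. Chang, T. Saranurak. Deterministic distributed expander decomposition and routing with applications in distributed derandomization. FOCS 2020.
\bibitem{CKL22} L. Chen, R. Kyng, Y. P. Liu, R. Peng, M. Probst Gutenberg, S. Sachdeva. Maximum flow and minimum-cost flow in almost-linear time. FOCS 2022.
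\bibitem{CKL24} L. Chen, R. Kyng, Y. P. Liu, S. Meierhans, M. Probst Gutenberg. Almost-linear time algorithms for incremental graphs: cycle detection, SCCs, $s$-$t$ shortest path, and minimum-cost flow. STOC 2024.
\bibitem{CGL20} J. Chuzhoy, Y. Gao, J. Li, D. Nanongkai, R. Peng, T. Saranurak. A deterministic algorithm for balanced cut with applications to dynamic connectivity, flows, and beyond. FOCS 2020.
\bibitem{CLMW26} B. Cui, H. Li, X. Miao, H. Wang. Partially dynamic single-source shortest paths in almost-linear time. arXiv:2610.07468, 2026.
\bibitem{ES81} S. Even, Y. Shiloach. An on-line edge-deletion problem. J. ACM 28(1), 1981.
\bibitem{GK07} N. Garg, J. K\"onemann. Faster and simpler algorithms for multicommodity flow and other fractional packing problems. SIAM J. Comput. 37(2), 2007.
\bibitem{GVY96} N. Garg, V. Vazirani, M. Yannakakis. Approximate max-flow min-(multi)cut theorems and their applications. SIAM J. Comput. 25(2), 1996.
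\bibitem{GT88} A. Goldberg, R. Tarjan. A new approach to the maximum-flow problem. J. ACM 35(4), 1988.
\bibitem{GHKMZ26} G. Goranci, M. Henzinger, P. Kiss, A. Momeni, G. Z\"ocklein. Dynamic hierarchical $j$-tree decomposition and its applications. arXiv:2601.09139, 2026.
\bibitem{GRST21} G. Goranci, H. R\"acke, T. Saranurak, Z. Tan. The expander hierarchy and its applications to dynamic graph algorithms. SODA 2021.
\bibitem{HKPW23} Y. Hua, R. Kyng, M. Probst Gutenberg, Z. Wu. Maintaining expander decompositions via sparse cuts. SODA 2023.
\bibitem{KP15} D. Kang, J. Payor. Flow rounding. arXiv:1507.08139, 2015.
\bibitem{KKOV07} R. Khandekar, S. Khot, L. Orecchia, N. Vishnoi. On a cut-matching game for the sparsest cut problem. Technical report, UC Berkeley, 2007.
\bibitem{King99} V. King. Fully dynamic algorithms for maintaining all-pairs shortest paths and transitive closure in digraphs. FOCS 1999.
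\bibitem{KMPS26} R. Kyng, S. Meierhans, M. Probst Gutenberg, A. Sulser. A simpler and faster min-cost flow solver via min-ratio cycles from distance oracles. arXiv:2609.23852, 2026.
\bibitem{LR99} T. Leighton, S. Rao. Multicommodity max-flow min-cut theorems and their use in designing approximation algorithms. J. ACM 46(6), 1999.
\bibitem{LRW25} J. Li, S. Rao, D. Wang. Congestion-approximators from the bottom up. SODA 2025.
\bibitem{Mad10} A. Madry. Fast approximation algorithms for cut-based problems in undirected graphs. FOCS 2010.
\bibitem{PT07} M. P\u{a}tra\c{s}cu, M. Thorup. Planning for fast connectivity updates. FOCS 2007.
\bibitem{Rac02} H. R\"acke. Minimizing congestion in general networks. FOCS 2002.
\bibitem{SW19} T. Saranurak, D. Wang. Expander decomposition and pruning: faster, stronger, and simpler. SODA 2019.
\bibitem{She13} J. Sherman. Nearly maximum flows in nearly linear time. FOCS 2013.
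\bibitem{SP24} A. Sulser, M. Probst Gutenberg. A simple and near-optimal algorithm for directed expander decompositions. Preprint, 2024.
\end{thebibliography}

\end{document}
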